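\documentclass{article}
\usepackage[text={5.7in,7.9in},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\DeclareMathOperator\Var{Var}
\DeclareMathOperator\dist{dist}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\hk}{\mathsf{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ii}{\mathrm{i}}

\newtheorem{stat}{Statement}[section]
\newtheorem{proposition}[stat]{Proposition}
\newtheorem{theorem}[stat]{Theorem}
\newtheorem{lemma}[stat]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[stat]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A Poisson limit theorem for the intermittent islands of stochastic heat equations in every dimension}
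\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the geometry of the tall peaks of the solution to $\partial_tu=\frac12\Delta u+\sigma(u)\dot W$, $u(0,\cdot)=1$, in a box with volume of order $e^{\lambda t}$. The noise is space-time white on $\R$, or white in time and of finite range in space on $\R^d$. For $\sigma(u)=u$, with moment Lyapunov exponents $\gamma(p)$, we prove that
\begin{itemize}
\item[(i)] the threshold $p_*$ above which $\gamma(p)/p$ increases strictly is either $0$ or at least $1+2/d$, and it is $0$ when $d\le2$;
\item[(ii)] on $(p_*,\infty)$ the function $\gamma$ is analytic and $\gamma''>0$;
\item[(iii)] for $p>p_*$ and $\lambda=p\gamma'(p)-\gamma(p)$, the rescaled solution converges to a Poisson process of islands of bounded width, whose shapes are i.i.d.\ and decay exponentially;
\item[(iv)] the spatial average has $p$-stable fluctuations if $p<2$, and the islands share the mass according to a Poisson--Dirichlet law if $p<1$.
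\end{itemize}
For $p>1$ the limit theorems extend to asymptotically linear $\sigma$, with the same exponents and the same shapes. The proofs do not rely on integrability.
\end{abstract}

\section{Introduction and main results}\label{sec1}

Let $u$ be the mild solution of the stochastic heat equation
\begin{equation}\label{SHE}
\begin{cases}
\partial_tu(t,x)=\frac12\Delta u(t,x)+\sigma(u(t,x))\dot W(t,x),& t>0,\ x\in\R^d,\\
u(0,x)=1,&x\in\R^d.
\end{cases}
\end{equation}
The noise is built from a space-time white noise $\xi$ in one of two ways:
\begin{itemize}
\item[(W)] $d=1$ and $\dot W=\xi$;
\item[(C)] $d\ge1$ and $\dot W=\phi*\xi$ (convolution in space), where $0\le\phi\in C_c^\infty(\R^d)$ and $\phi\not\equiv0$.
\end{itemize}
The function $\sigma$ is Lipschitz and satisfies, for some $\epsilon_0\in(0,1)$,
\begin{equation}\label{sigma}
\sigma(0)=0,\qquad \mathrm L_\sigma:=\inf_{w\ne0}\Big|\frac{\sigma(w)}w\Big|>0,\qquad |\sigma(w)-w|\le Cw^{1-\epsilon_0}\quad(w\ge0).
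\end{equation}
Any other asymptotic slope can be reduced to $1$ by scaling. The solution is nonnegative \cite{Mueller,CH}, stationary in $x$, and has mean one. We write $U$ for the solution when $\sigma(w)=w$, the parabolic Anderson model. Its moment Lyapunov exponents
\[
\gamma(p):=\lim_{t\to\infty}\frac1t\log\E[U(t,0)^p],\qquad p>0,
\]
form a convex function with $\gamma(0+)=\gamma(1)=0$ (Lemma \ref{lem:growth}). Put
\[
p_*:=\inf\{p>0:\ \gamma(p)>2\gamma(p/2)\}.
\]
By convexity, $\gamma(p)/p$ is constant on $(0,p_*]$ and strictly increasing on $(p_*,\infty)$. So $(p_*,\infty)$ is the range in which the moments are intermittent in the sense of Carmona and Molchanov \cite{CM}. This property is usually interpreted as saying that the solution concentrates on small, remote islands. Our main result, Theorem \ref{islands}, turns the interpretation into a limit theorem. The first two theorems identify its range and its scales.

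\begin{theorem}\label{full}(Intermittency of All Orders)
Either $p_*=0$ or $1+\frac2d\le p_*<\infty$. The first alternative holds if and only if $\gamma(1/2)<0$, and it always holds when $d\le2$.
\end{theorem}

We call $p$ \emph{admissible} if $p>p_*$ and either $\sigma(w)\equiv w$ or $p>1$.

\begin{theorem}\label{sharp}(Analyticity and Sharp Asymptotics)
On $(p_*,\infty)$ the function $\gamma$ is real analytic and $\gamma''>0$. For admissible $p$, set
\[
\lambda:=p\gamma'(p)-\gamma(p),\qquad b_t:=t^{-1/(2p)}e^{\gamma'(p)t}.
\]
There are constants $C_\sigma(p)>0$ and $c>0$ such that, as $t\to\infty$,
\begin{align}
\E[u(t,0)^p]&=C_\sigma(p)\,e^{\gamma(p)t}\big(1+O(e^{-ct})\big),\label{eq:moments}\\
e^{\lambda t}\,\P\{u(t,0)>xb_t\}&\longrightarrow\frac{C_\sigma(p)}{p\sqrt{2\pi\gamma''(p)}}\,x^{-p}\qquad\text{for every }x>0.\label{eq:tail}
\end{align}
\end{theorem}

Now let $L:=e^{\lambda t/d}$ and $\Lambda_L:=[-L,L]^d$. The grid $\lfloor t^3\rfloor\Z^d$ cuts $\Lambda_L$ into blocks $\Lambda_i$, and we fix a point $x_i$ in each. A \emph{test function} is a bounded map $\Phi(x,g)\ge0$, defined for $x\in[-1,1]^d$ and bounded integrable $g:\R^d\to\R$, with three properties. It is Lipschitz for the norm $|x|+\int|g|+\sup|g|$. It does not change when $g$ is translated. For some $\epsilon>0$, it vanishes whenever $\sup|g|\le\epsilon$.

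\begin{theorem}\label{islands}(The Poisson Process of Islands)
Let $p$ be admissible. There are a constant $\kappa>0$ and a random continuous function $\Theta:\R^d\to[0,1]$, with
\[
\max\Theta=1\qquad\text{and}\qquad\E\Big[\sup_{|y|>R}\Theta(y)\Big]\le Ce^{-cR},
\]
for which the following holds. Let $(X_k,A_k)_{k\ge1}$ be a Poisson process on $[-1,1]^d\times(0,\infty)$ with intensity $\kappa\,dx\,pa^{-p-1}da$, and let $\Theta_k$ be copies of $\Theta$, independent of it and of each other. Then for every test function $\Phi$,
\[
\sum_i\Phi\Big(\frac{x_i}L,\ \frac{u(t,\cdot)\1_{\Lambda_i}}{b_t}\Big)\xrightarrow{\ \mathcal L\ }\sum_k\Phi(X_k,A_k\Theta_k)\qquad\text{as }t\to\infty.
\]
The law of $\Theta$ depends on $p$ and on the noise, but not on $\sigma$.
\end{theorem}

\begin{remark}
Space is not rescaled inside a block, so the islands have width of order one. With probability close to one, $u(t,\cdot)\le\epsilon b_t$ on all of $\Lambda_L$ outside a bounded number of balls of bounded radius. Also
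\[
\P\Big\{\max_{\Lambda_L}u(t,\cdot)\le xb_t\Big\}\longrightarrow\exp(-2^d\kappa x^{-p}).
\]
Equivalently, the maximum of the KPZ height $\log u$, centered by $\gamma'(p)t-\frac1{2p}\log t$, has a Gumbel limit.
\end{remark}

\begin{theorem}\label{averages}(Time-Dependent Averages)
Let $p<2$ be admissible.
\begin{itemize}
\item[(i)] If $p<1$, then $b_t^{-1}\int_{\Lambda_L}u(t,x)\,dx$ converges in law to the positive $p$-stable variable $\sum_kA_k\int\Theta_k$. The ranked fractions $\int_{\Lambda_i}u/\int_{\Lambda_L}u$ converge to the Poisson--Dirichlet law $\mathrm{PD}(p,0)$.
\item[(ii)] If $p\ge1$, then $b_t^{-1}\int_{\Lambda_L}(u(t,x)-a_t)\,dx$ converges to a nondegenerate $p$-stable law that is totally skewed to the right. Here $a_t=1$ for $p>1$, and $a_t=\E[u(t,0)\wedge b_t]$ for $p=1$.
\end{itemize}
\end{theorem}

Let us see which boxes are covered. The map $p\mapsto\lambda$ has derivative $p\gamma''(p)>0$. It is unbounded, because $(\gamma(p)/p)'=\lambda/p^2$ and $\gamma(p)/p\to\infty$. If $p_*=0$, it tends to zero with $p$, because $0\le\lambda\le\gamma(2p)-2\gamma(p)$. Hence \emph{for the parabolic Anderson model with $d\le2$, or with $\gamma(1/2)<0$ in any dimension, Theorem \ref{islands} applies to every $\lambda>0$}. For nonlinear $\sigma$ and the same noises, it applies to every $\lambda>\gamma'(1)$. We do not treat $p\le1$ for nonlinear $\sigma$. When $p_*>0$, which requires $d\ge3$, we do not treat $\lambda\le p_*\gamma'(p_*+)$.

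Our starting point is the work of Kim and Yi \cite{KY}. In case (W), and without the last condition in \eqref{sigma}, they proved laws of large numbers and central limit theorems for $\int_{\Lambda_L}u$ when $\lambda$ is large. Their thresholds are expressed through upper and lower Lyapunov exponents of $u$. They showed that the central limit theorem fails for small $\lambda$, and they left open the transition range that Cranston and Molchanov \cite{CM2} had considered on $\Z^d$. Under \eqref{sigma}, formula \eqref{eq:moments} shows that their upper and lower exponents coincide for $p>1$. Theorems \ref{islands} and \ref{averages} describe what replaces Gaussian fluctuations, and Theorem \ref{averages}(i) gives the transition range of the linear equation.

For potentials that do not depend on time, the geometric picture of intermittency was established by G\"artner, K\"onig and Molchanov \cite{GKM}. Stable limits were obtained by Ben Arous, Molchanov and Ram\'irez \cite{BMR19} and recently by Kim, Kim and Yi \cite{KKY}. These works use the eigenfunctions of a random Schr\"odinger operator, which are not available here. For noise that is white in time, \cite{KKY} and \cite{KT} record stable fluctuations as an expectation. In case (W), the lengths of islands at a fixed time were bounded in \cite{CJK12}, and macroscopic dimensions of the set of peaks were studied in \cite{KKX}. The linear equation in case (W) is integrable. This gives $\gamma(p)=p(p^2-1)/24$ \cite{DT,GL}, so that $\lambda=p^3/12$, as well as large-scale conditional shapes \cite{GH}. Without integrability, existence of the exponents and strict monotonicity of $\gamma(p)/p$ for large $p$ are known in wide generality; see \cite{CM,BCCK}. We know of no earlier proof that $\gamma$ is analytic in case (C), and of no limit theorem for the islands in either case.

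The proofs rest on one idea. We think of $\E[U^p]$ as describing a real number $p$ of attracting particles. The inequality $\gamma(p)>2\gamma(p/2)$ says that it is costly for them to split into two distant groups. We show that it confines the solution to a bounded region under the measure tilted by the $p$-th power of the mass. Confinement forces the solution to forget its initial shape. The two facts together give a spectral gap for a transfer operator acting on homogeneous, translation invariant functions of the whole profile.

Several ingredients are borrowed. Transfer operators of this type come from products of finite random matrices \cite{LePage,GLP,HH,BM}; the new difficulty is that space is infinite. The role of the splitting inequality is modeled on the HVZ theorem for $N$-body Hamiltonians. Polymer endpoints modulo translations were studied as a Markov chain by Bates and Chatterjee \cite{BC}. The proof of Theorem \ref{full} adapts the use of rare local gains by Junk \cite{Junk} and Junk and Lacoin \cite{JL1,JL2}, who proved the bound $1+2/d$ for lattice polymers in weak disorder. We apply it also at strong disorder, after normalizing by the quenched growth rate. The lattice analogue of $\gamma(1/2)<0$ for $d\le2$ is in \cite{CV,Lacoin}. Localization is taken from \cite{CJK13}, and blocks separated by strips from \cite{BMR05,KY}. The passage from tails to clusters follows the scheme of \cite{DH,BS,BPS}.

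Section \ref{sec2} collects the basic estimates. Theorems \ref{full}, \ref{sharp}, \ref{islands} and \ref{averages} are proved in Sections \ref{sec3}--\ref{sec6}, in this order.

\section{Preliminaries}\label{sec2}

The constants $c,C>0$ may depend on the noise, on $\sigma$ and on the exponents under discussion, but not on $t$. We write $\|X\|_k=(\E|X|^k)^{1/k}$ and $\langle\mu,g\rangle=\int\mu g$, and $\hk_t$ is the heat kernel. For $j\in\Z^d$, put
\[
Q_j:=j+[0,1)^d,\qquad M_j(g):=\sup_{Q_j}|g|,\qquad\mu_j:=\int_{Q_j}|\mu|.
\]
We constantly use the subadditivity of $x^r$ for $r\le1$, and the conditional Minkowski inequality
\begin{equation}\label{mink}
\Big\|\sum_ia_iX_i\Big\|_k\le\Big\|\sum_ia_i\|X_i\|_k\Big\|_k\qquad(k\ge1),
\end{equation}
valid when the nonnegative families $(a_i)$ and $(X_i)$ are independent of each other.

\subsection{The Green's function}

Let $Z_{s,t}(x,y)$ be the value at $(t,y)$ of the solution of the linear equation started from $\delta_x$ at time $s$. We drop the index $s$ when it is $0$, here and for similar objects below. The solution started from $\mu$ is $\mu Z_{s,t}:=\int\mu(x)Z_{s,t}(x,\cdot)\,dx$. We use three standard properties.
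\begin{itemize}
\item[(Z1)] The kernel $Z_{s,t}$ is continuous, strictly positive and determined by the noise in $[s,t]$. Its mean is $\hk_{t-s}(x-y)$, and $Z_{s,t}Z_{t,t'}=Z_{s,t'}$.
\item[(Z2)] It is covariant under space-time shifts of $\xi$. Its transpose has the same law as itself.
\item[(Z3)] With $\bar Z_{s,t}(i,j):=\sup_{Q_i\times Q_j}Z_{s,t}$, we have $\sup_{1\le t\le2}\|\bar Z_t(0,j)\|_k\le C_ke^{-c|j|^2}$ for all $k$.
\end{itemize}
In case (W), see \cite[Sections 2 and 3]{AJRS}. In case (C), they follow from the Feynman--Kac formula over Brownian bridges. In both cases (Z3) is Kolmogorov's criterion for $Z_t(x,y)/\hk_t(x-y)$, which is stationary in $(x,y)$ and H\"older continuous in every $L^k(\Omega)$.

For a parameter $r\in(0,1]$, define
\[
[\mu]:=\sum_j\mu_j^r,\qquad S_{s,t}(i):=\sum_j\bar Z_{s,t}(i,j)^r,\qquad I_{s,t}(i,j):=\inf_{Q_j}\1_{Q_i}Z_{s,t}.
\]
The functional $[\,\cdot\,]$ is subadditive. By (Z1),
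\begin{equation}\label{chain}
I_{s,t'}(i,k)\ge I_{s,t}(i,j)I_{t,t'}(j,k),\qquad\bar Z_{s,t'}(i,k)\le\sum_j\bar Z_{s,t}(i,j)\bar Z_{t,t'}(j,k),
\end{equation}
and $M_j(\mu Z_{s,t})\le\sum_i\mu_i\bar Z_{s,t}(i,j)$. Cutting $[0,t]$ into intervals with lengths in $[1,2]$, we get from \eqref{mink}, \eqref{chain} and (Z3) that
\begin{equation}\label{crude}
\Big\|\sum_je^{|j|}\bar Z_t(0,j)^r\Big\|_k\le e^{C_kt}\qquad(t\ge1,\ k\ge1).
\end{equation}

\begin{lemma}\label{lem:growth}
Let $q>0$, $r\le q\wedge1$ and $m=q/r$. The limit $\gamma(q)$ exists and is also the exponential growth rate of $\E\max_jI_t(0,j)^q$ and of $\E S_t(0)^m$. For $t\ge1$,
\begin{gather}
\E\max_jI_t(0,j)^q\le e^{\gamma(q)t}\le\E S_t(0)^m,\label{sandwich}\\
\E\max_j(\1_{Q_0}Z_t)_j^q\le Ce^{\gamma(q)t},\qquad\|S_{t+2}(0)\|_m\le C\big\|[\1_{Q_0}Z_t]\big\|_m.\label{smooth}
\end{gather}
Moreover $\gamma(0+)=0$.
\end{lemma}

\begin{proof}
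Let $v_t=\E\max_jI_t(0,j)^q$. Restarting from a maximizing cube in \eqref{chain} gives $v_{t+s}\ge v_tv_s$. We also have
\begin{equation}\label{onestep}
I_{t+1}(0,j)\ge(\1_{Q_0}Z_t)_j\inf_{Q_j\times Q_j}Z_{t,t+1}.
\end{equation}
With the Paley--Zygmund inequality, this bounds $v_t$ away from zero on compact subsets of $[2,\infty)$. By Fekete's lemma and \eqref{crude}, $t^{-1}\log v_t$ has a finite limit $\gamma$, and $v_t\le e^{\gamma t}$. The first bound in \eqref{smooth}, with this $\gamma$, follows from \eqref{onestep}. The second follows from \eqref{mink} and
\[
\bar Z_{t+2}(0,k)\le\sum_{i,j}\bar Z_1(0,i)\,(\1_{Q_i}Z_{1,t+1})_j\,\bar Z_{t+1,t+2}(j,k).
\]
For any $K\ge1$,
\[
[\1_{Q_0}Z_t]\le C(Kt)^d\max_j(\1_{Q_0}Z_t)_j^r+e^{-Kt}\sum_je^{|j|}\bar Z_t(0,j)^r.
\]
Taking $K$ large and noting $v_t\le\E S_t(0)^m$, we see that $\E S_t(0)^m$ has growth rate $\gamma$. It is submultiplicative by \eqref{mink} and \eqref{chain}, so it is at least $e^{\gamma t}$.

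By (Z2), $U(t,0)$ has the law of $\int Z_t(0,y)\,dy$. This integral lies between $\inf_{Q_0}Z_1(0,\cdot)\max_jI_{1,t}(0,j)$ and $S_t(0)^{1/r}$, so $\gamma=\gamma(q)$. Finally, $\log v_1\le\gamma(q)\le0$ for $q\le1$, and $v_1\to1$ as $q\to0$.
\end{proof}

\subsection{Localization and linearization}

Let $v$ solve the equation in \eqref{SHE} from a nonrandom initial function with values in $[0,1]$. For a Borel set $A\subset\R^d$, let $v^A$ solve the same problem with $\dot W$ replaced by $\1_A(x)\dot W$. Solutions attached to several sets $A$ are independent once the mutual distances of the sets exceed a fixed constant.

\begin{lemma}\label{lem:local}
\begin{itemize}
\item[(i)] For $t\ge1$, $\|M_j(v(t)-v^A(t))\|_2\le\exp\{Ct-\dist(Q_j,A^c)\}$.
\item[(ii)] For $q\ge1$, $t\ge0$ and $s\in[1,2]$,
\[
\|M_0(u(t+s)-u(t)Z_{t,t+s})\|_q\le C\|M_0(u(t))\|_q^{1-\epsilon_0}.
\]
\end{itemize}
\end{lemma}

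\begin{proof}
Fix $k>4d\vee q$. For a weight $\omega>0$ such that $\log\omega$ is $1$-Lipschitz, put $\mathcal N(X)=\sup_{t,x}e^{-\beta t}\|X(t,x)\|_k/\omega(x)$. Let $\mathcal IX$ be the stochastic convolution of the heat kernel with $X\dot W$. Since $\hk_s(y)e^{|y|}\le Ce^s\hk_{2s}(y)$, the Burkholder--Davis--Gundy inequality gives
\[
\mathcal N(\mathcal IX)^2\le C\mathcal N(X)^2\int_0^\infty e^{-2(\beta-1)s}(1+s^{-1/2})\,ds.
\]
We fix $\beta$ so large that $\mathcal I$ has norm at most $1/(2+2\,\mathrm{Lip}(\sigma))$. The same computation bounds the $L^k$ norms of the increments of $\mathcal IX(t)$ on $Q_j$ by $Ce^{\beta t}\omega(j)|x-x'|^{1/4}\mathcal N(X)$. By Kolmogorov's criterion,
\begin{equation}\label{kolm}
\|M_j(\mathcal IX(t))\|_k\le Ce^{\beta t}\omega(j)\mathcal N(X).
\end{equation}
The norms used below are finite by Picard iteration.

For (i), take $\omega=\delta+e^{-\dist(\cdot,A^c)}$. We have $v-v^A=\mathcal IX$ with $|X|\le\mathrm{Lip}(\sigma)(|v-v^A|+\1_{A^c}|v|)$. Hence $\mathcal N(X)\le C$ uniformly in $\delta$. Apply \eqref{kolm} and let $\delta\to0$.

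For (ii), condition on $u(t)$, restart the clock at $t$, and take $\omega=e^{|x|}$. Then $\mathcal N(u)\le CG$, where $G=\sup_xe^{-|x|}u(t,x)$. The difference of the two solutions is $\mathcal IX$ with $|X|\le|\mathcal IX|+Cu^{1-\epsilon_0}$, by \eqref{sigma}. Hence $\mathcal N(X)\le CG^{1-\epsilon_0}$. It remains to use \eqref{kolm} and $\|G\|_q\le C\sum_je^{-|j|}\|M_j(u(t))\|_q$.
\end{proof}

\section{Proof of Theorem \ref{full}}\label{sec3}

In this section we suppose that $0<p_*<1+2/d$ and reach a contradiction. There is $\gamma_0$ such that $\gamma(q)=\gamma_0q$ for $q\le p_*$, and $\gamma_0=0$ if $p_*\ge1$. We multiply $Z_{s,t}$ by $e^{-\gamma_0(t-s)}$ and keep the notation. The exponents then vanish on $(0,p_*]$ and are positive beyond $p_*$. For $t\in\N$, let
\[
X_t(j):=I_t(0,j),\qquad X_t^*:=\max_jX_t(j),\qquad\tau_x:=\min\{t\ge1:X_t^*\ge x\}.
\]
The next lemma says that a gain by a factor $x$ has probability roughly $x^{-p_*}$, and that attempts from different cubes add up.

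\begin{lemma}\label{lem:gain}
\begin{itemize}
\item[(i)] For $x>1$, $\P\{\tau_x<\infty\}\le x^{-p_*}$.
\item[(ii)] Fix $p>p_*$ and $K>0$, and put $N=\lceil\log^2T\rceil$. Let $J\subset\Z^d$ and let $y_j\in[1,T^K]$ satisfy $\sum_{j\in J}y_j^{-p}\le1$. For all large $T$, uniformly in these data,
\[
\P\{I_s(j,k)\ge y_j\text{ for some }j\in J,\ k\in\Z^d,\ s\in\{1,\dots,N\}\}\ge cN^{-2d}\sum_{j\in J}y_j^{-p}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{chain}, the strong Markov property and \eqref{sandwich},
\[
\P\{\tau_x\le T\}^k\le\P\{\tau_{x^k}\le kT\}\le kTx^{-kp_*}.
\]
Take $k$-th roots, and let $k\to\infty$ and then $T\to\infty$. This proves (i).

The moments of $X_s^*$ with orders in $(p_*,p)$ are unbounded in $s$. So $\P\{X_s^*>y\}\le y^{-p}$ cannot hold for all $s\in\N$ and $y>1$. Hence there are $s_0$, $R_0$ and $y_0>1$ with
\[
\P\Big\{\max_{|k|\le R_0}X_{s_0}(k)\ge y_0\Big\}\ge y_0^{-p}.
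\]
Let $B_j=\max\{I_s(j,k):s\in\{1,\dots,N\},\ |k-j|\le N\}$. Chaining $O(\log T)$ such gains gives $\P\{B_j\ge3y_j\}\ge(3y_0y_j)^{-p}$.

Define $B_j'$ in the same way, with the noise removed outside the ball of radius $N^2$ about $j$. By Lemma \ref{lem:local}(i), $\P\{|B_j-B_j'|>1\}\le e^{CN-N^2}$, which is negligible compared with $N^{-2d}y_j^{-p}$. Some coset of $3N^2\Z^d$ carries a fraction at least $(3N^2)^{-d}$ of $\sum_Jy_j^{-p}$. On that coset the events $\{B_j'\ge2y_j\}$ are independent and have probabilities at least $cy_j^{-p}$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{full}]
Choose $q<1\wedge p_*$ and $\beta$ so that $\beta(p_*/q-1)<1$, with $\beta>d$ if $p_*\le1$ and $\beta>d/2$ if $p_*>1$. This is possible because $p_*<1+2/d$. By \eqref{onestep}, \eqref{smooth} and \eqref{sandwich} with $r=q$,
\begin{equation}\label{spread}
\sum_j\E X_t(j)^q\ge c\qquad(t\ge2).
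\end{equation}
Let $J=\{j:|j|\le T^{\beta/d}\}$ and $x=T^K$. For $2\le t\le T$, we remove three parts of this sum.
\begin{itemize}
\item The sites outside $J$ contribute $o(1)$, since $\E X_t(j)^q\le\big(e^{-\gamma_0t}(\hk_t*\1_{Q_0})_j\big)^q$.
\item The terms with $j\in J$ and $X_t(j)<1/x$ contribute at most $|J|x^{-q}$.
\item On $\{\tau_x\le t\}$, the sites of $J$ contribute at most $|J|x^{q-p_*}$. This follows from H\"older's inequality, \eqref{sandwich} and Lemma \ref{lem:gain}(i).
\end{itemize}
Fix $K$ so large that the last two bounds tend to zero. Let $J_t=\{j\in J:X_t(j)\ge1/x\}$ on $\{\tau_x>t\}$, and let $J_t$ be empty otherwise. Then $\E\sum_{J_t}X_t(j)^q\ge c$ for large $T$. For $p>p_*$, H\"older's inequality gives
\[
\E\sum_{j\in J_t}X_t(j)^p\ge cT^{-\beta(p/q-1)}.
\]
Condition on the noise up to time $t$ and apply Lemma \ref{lem:gain}(ii) with $y_j=x^2/X_t(j)\in[x,x^3]$, $j\in J_t$. We obtain
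\[
\P\{t<\tau_{x^2}\le t+N\}\ge cN^{-2d}x^{-2p}T^{-\beta(p/q-1)}.
\]
These events are disjoint as $t$ runs over the multiples of $N$. By Lemma \ref{lem:gain}(i),
\[
1\ge cN^{-2d-1}T^{1-\beta(p/q-1)-2K(p-p_*)}.
\]
The exponent of $T$ is positive when $p$ is close to $p_*$. This is the desired contradiction.

We return to the original normalization. In case (C), with independent Brownian motions $B^i$ and $R=\phi*\phi(-\,\cdot)\ge0$,
\[
\E U(t,0)^k=\mathbf E\exp\sum_{i<j\le k}\int_0^tR(B_s^i-B_s^j)\,ds.
\]
Keeping all motions in a small ball gives $\gamma(k)\ge ck^2-Ck$. So $\gamma(p)/p\to\infty$ and $p_*<\infty$. If $d\le2$, then $\Delta+R$ has a positive eigenvalue \cite{Simon}, and $\gamma(2)>0$. In case (W) these facts follow from $\gamma(k)=k(k^2-1)/24$. Thus $p_*<2\le1+2/d$ for $d\le2$, and so $p_*=0$. Finally, $\gamma(1/2)<0$ is equivalent to $p_*<1$, and hence to $p_*=0$.
\end{proof}

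\section{Proof of Theorem \ref{sharp}}\label{sec4}

In this section we construct the transfer operator and prove that it has a spectral gap. Fix $p>p_*$ and put
\[
r:=\min\{1/2,\,p/4\},\qquad n:=\frac p{2r}\ge2,\qquad Y_{s,t}:=e^{-\gamma(p)(t-s)/p}Z_{s,t}.
\]
From now on $S_{s,t}$ is built from $Y$ instead of $Z$. For a parameter $\theta\in(0,1]$, let
\[
V(\mu):=\sum_{i,j}e^{\theta|i-j|}\mu_i^r\mu_j^r,\qquad[\mu]_\theta:=\sum_je^{\theta|j|}\mu_j^r,
\]
so that $[\mu]^2\le V(\mu)\le[\mu]_\theta^2$. Let $\cC$ be the cone of nonnegative $\mu\in L^1(\R^d)$ with $[\mu]_\theta<\infty$. It is a separable metric space for $[\mu-\mu']_\theta$.

For $\mu\ne0$, let $o=o(\mu)$ be the lexicographically first minimizer of $i\mapsto\sum_je^{\theta|j-i|}\mu_j^r$. Averaging over $i$ with weights $\mu_i^r$ gives the first of the bounds
\begin{equation}\label{center}
\sum_je^{\theta|j-o|}\mu_j^r\le\frac{V(\mu)}{[\mu]},\qquad\sum_{|j-o|>R}\mu_j^r\le e^{-\theta R/2}V(\mu)^{1/2}.
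\end{equation}
The second holds because its left side is at most both $[\mu]$ and $e^{-\theta R}V(\mu)/[\mu]$.

\subsection{Confinement and loss of memory}

\begin{lemma}\label{lem:confine}
We can fix $\theta$ so that, for all $t\ge1$, $\mu\in\cC$ and $i,j\in\Z^d$,
\begin{align}
\|S_t(0)\|_{2n}&\le C,\qquad\big\|[\mu Y_t]\big\|_{2n}\le C[\mu],\label{ca}\\
\|V(\mu Y_t)\|_n&\le C\big(e^{-ct}V(\mu)+[\mu]^2\big),\label{cb}\\
\|S_t(i)S_t(j)\|_n&\le C\big(e^{-ct}+e^{-\theta|i-j|}\big).\label{cc}
\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:growth}, $\E S_t(0)^n$ has growth rate $\gamma(p/2)-\gamma(p)/2<0$. Fix $s\ge1$ with $\|S_s(0)\|_n^2<1/2$. By \eqref{crude}, we can then fix $\theta$ so that
\[
S^\theta(i):=\sum_je^{\theta|j-i|}\bar Y_s(i,j)^r
\]
also satisfies $\|S^\theta(0)\|_n^2<1/2$. Spatial shifts of white noise are mixing, so there is $R_0$ such that
\begin{equation}\label{split}
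\|S^\theta(i)S^\theta(j)\|_n\le\tfrac12\qquad\text{for }|i-j|>R_0.
\end{equation}
Since $V(\mu Y_s)\le\sum_{i,j}e^{\theta|i-j|}\mu_i^r\mu_j^rS^\theta(i)S^\theta(j)$, we get
\begin{equation}\label{drift}
\|V(\mu Y_s)\|_n\le\tfrac12V(\mu)+C\sum_j\mu_j^{2r}\le\tfrac34V(\mu)+C'\max_j\mu_j^{2r}.
\end{equation}
The last step uses \eqref{center} with a large $R$.

Apply \eqref{drift} conditionally with $\mu=\1_{Q_0}Y_t$. The first bound in \eqref{smooth} gives
\[
\|V(\1_{Q_0}Y_{t+s})\|_n\le\tfrac34\|V(\1_{Q_0}Y_t)\|_n+C.
\]
Times in $[1,1+s]$ are covered by \eqref{crude}, so $\|V(\1_{Q_0}Y_t)\|_n$ is bounded. The second bound in \eqref{smooth} now gives \eqref{ca}. Iterating \eqref{drift} and using \eqref{ca} for its last term gives \eqref{cb}.

Put $\psi_t(k)=\|S_t(0)S_t(k)\|_n$. By \eqref{ca} there is $K$ such that $\psi_t(k)\le Ke^{-\theta R_0}$ for all $t\ge1$ and $k$. Suppose that $\psi_t\le a+Ke^{-\theta|\cdot|}$ for some $a\ge0$. For $|k|>R_0$, \eqref{mink}, \eqref{chain} and \eqref{split} give
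\[
\psi_{t+s}(k)\le\Big\|\sum_{j,j'}\bar Y_s(0,j)^r\bar Y_s(k,j')^r\psi_t(j'-j)\Big\|_n\le\tfrac12\big(a+Ke^{-\theta|k|}\big).
\]
Thus $\psi_{t+s}\le a/2+Ke^{-\theta|\cdot|}$ everywhere, and \eqref{cc} follows by induction.
\end{proof}

Next we show that solutions driven by the same noise become proportional.

\begin{lemma}\label{lem:memory}
There is a sequence $\epsilon_t\to0$, $t\in\N$, with the following property. Let $\eta\le\zeta$ in $\cC$ with $\zeta\ne0$, and let $\alpha=\int\eta Y_t/\int\zeta Y_t\in[0,1]$. Then
\[
\big\|[\eta Y_t-\alpha\zeta Y_t]\big\|_{2n}\le\epsilon_tV(\zeta)^{1/2}.
\]
\end{lemma}

\begin{proof}
For $0\le k\le t$, with $Y_{k,k}$ the identity, put
\[
\zeta^k=\zeta Y_k,\qquad g^k=(\eta-\alpha\zeta)Y_k,\qquad w^k(x)=\int Y_{k,t}(x,y)\,dy,\qquad D_k=\int|g^k|w^k.
\]
Then $|g^k|\le\zeta^k$ and $\int g^kw^k=0$. Write $g^k_\pm$ for the positive and negative parts, and abbreviate $Y=Y_{k,k+1}$. We have
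\begin{equation}\label{cancel}
\frac{D_k}2=\int(g^k_\pm Y)w^{k+1},\qquad\frac{D_k-D_{k+1}}2=\int\min(g^k_+Y,g^k_-Y)w^{k+1}\ge0.
\end{equation}
Let $B$ be the union of the cubes $Q_j$ with $|j-o(\zeta^k)|\le2R$. Let $G$ be the event that $\sup_{B\times B}Y\le N\inf_{B\times B}Y$. Its conditional probability given the noise up to time $k$ is a constant $1-\delta_{R,N}$, and $\delta_{R,N}\to0$ as $N\to\infty$. Put
\[
O_k=\iint\zeta^k(x)Y(x,y)w^{k+1}(y)\big(1-\1_G\1_{B\times B}(x,y)\big)\,dx\,dy.
\]
We claim that
\begin{equation}\label{doeblin}
D_k\le2O_k+N(D_k-D_{k+1}).
\end{equation}
Off $G$ this is clear, because $D_k\le O_k$. On $G$, let $\rho=\inf_{B\times B}Y\cdot\min_\pm\int_Bg^k_\pm\cdot\int_Bw^{k+1}$. The two identities in \eqref{cancel} give $D_k/2\le O_k+N\rho$ and $(D_k-D_{k+1})/2\ge\rho$. This proves the claim.

With the convention $S_{t,t}=1$,
\[
O_k^r\le\sum_{i,j}(\zeta^k_i)^r\,\bar Y(i,j)^rS_{k+1,t}(j)\big(\1_{|i-o(\zeta^k)|>R}+\1_{|i-j|>R}+\1_{G^c}\big).
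\]
Condition on the noise up to time $k$ and use \eqref{center}, (Z3) and Lemma \ref{lem:confine}. This gives
\[
\|O_k^r\|_{2n}\le C\big(e^{-\theta R/2}+\delta_{R,N}^{1/(4n)}\big)V(\zeta)^{1/2}.
\]
Raise \eqref{doeblin} to the power $r$ and average over $k<t$. Since $D_t\le D_k$ and $D_0^r\le[\zeta^t]$, concavity yields
\[
D_t^r\le\frac1t\sum_{k<t}(2O_k)^r+(N/t)^r[\zeta^t].
\]
Letting $t$, $N$ and $R$ tend to infinity in this order shows that $\|D_t^r\|_{2n}/V(\zeta)^{1/2}\to0$, uniformly in $\eta$ and $\zeta$. Finally $D_t=\int|g^t|$, so \eqref{center} gives $[g^t]\le CR^dD_t^r+e^{-\theta R/2}V(\zeta^t)^{1/2}$ for every $R\ge1$. The lemma follows from \eqref{cb}.
\end{proof}

For $a,b\in\cC$, let $H(a,b):=[b]\min_{\alpha\ge0}[a-\alpha b]$. A minimizer satisfies $\alpha^r[b]\le2[a]$, and it can be taken in $[0,1]$ if $a\le b$. The function $H$ is $r$-homogeneous in each argument, subadditive in $a$, and at most $[a][b]$. Inserting minimizers gives
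\begin{equation}\label{Hlip}
H(a,b)\le H(a',b)+[a-a'][b],\qquad H(a,b)\le H(a,b')+3[a][b-b'].
\end{equation}

\begin{lemma}\label{lem:H}
There is a sequence $\epsilon_t'\to0$ such that $\|H(\eta Y_t,\mu Y_t)\|_n\le\epsilon_t'[\eta][\mu]$ for all $\eta,\mu\in\cC$ and $t\in\N$.
\end{lemma}

\begin{proof}
By subadditivity and homogeneity, we may assume that $\eta$ is supported in $Q_0$ and that $[\eta]=[\mu]=1$. Let $\mu'$ be the restriction of $\mu$ to $\bigcup_{|j|\le R}Q_j$, and put $\zeta=\eta+\mu'$. Then $V(\zeta)\le4e^{2\theta R}$. In the notation of the last proof, $\eta Y_t=\alpha\zeta^t+g^t$ and $\mu'Y_t=(1-\alpha)\zeta^t-g^t$. Since $H(\alpha\zeta^t,(1-\alpha)\zeta^t)=0$, \eqref{Hlip} gives
\[
H(\eta Y_t,\mu Y_t)\le4[g^t][\zeta^t]+3[\eta Y_t][(\mu-\mu')Y_t].
\]
By Lemma \ref{lem:memory}, \eqref{ca} and \eqref{cc}, the right side has $L^n$ norm at most $C(\epsilon_te^{\theta R}+e^{-ct}+e^{-\theta R})$. Let $R$ grow slowly with $t$.
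\end{proof}

\begin{lemma}\label{lem:support}
For nonzero $\mu\in\cC$, the law of $\mu Y_2$ has full support in $\cC$.
\end{lemma}

\begin{proof}
Let $v(s)=\mu Z_s$, and let $\Sigma$ be the support of the law of $v(2)$. Take $\psi\in C_c^\infty$ in case (W), and $\psi\in\phi*C_c^\infty$ in case (C). Both classes are dense in $C_0(\R^d)$; for the second, this is because $\hat\phi\ne0$ almost everywhere.

Let $v^\delta$ solve the linear equation with the extra drift $\delta^{-1}\1_{[2-\delta,2]}(s)\psi v^\delta$. By Girsanov's theorem, $v^\delta(2)\in\Sigma$ almost surely. On $[2-\delta,2]$, write the mild equation with the semigroup of $\frac12\Delta+\delta^{-1}\psi$. Up to time $\delta$, its kernel is at most $e^{\sup|\psi|}\hk_s$. So $v^\delta$ is bounded in $L^2(\Omega)$ there, uniformly in small $\delta$, and the stochastic integral is $O(\delta^{1/4})$ in $L^2(\Omega)$. The other term is
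\[
\mathbf E_y\Big[v(2-\delta,B_\delta)\exp\Big(\frac1\delta\int_0^\delta\psi(B_s)\,ds\Big)\Big],
\]
where $B$ is a Brownian motion from $y$. Hence $v^\delta(2,y)\to e^{\psi(y)}v(2,y)$ in $L^2(\Omega)$ for each $y$. Since $\E v^\delta(2,\cdot)\le C\hk_2*\mu$, dominated convergence gives $\E[v^\delta(2)-e^\psi v(2)]_\theta\to0$.

Thus $e^\psi v(2)\in\Sigma$ almost surely, simultaneously for a countable dense set of $\psi$. As $\Sigma$ is closed, this extends to all $\psi\in C_0(\R^d)$. The function $v(2)$ is continuous and strictly positive, so these multiples of it are dense in $\cC$.
\end{proof}

\subsection{The spectral gap}

For complex $z$ with $|\Re z-p|<r$, let $\cB_z$ be the Banach space of functions $f:\cC\to\mathbb C$ that are invariant under $\Z^d$-translations, satisfy $f(a\mu)=a^zf(\mu)$ for $a>0$, and have finite norm
\[
\|f\|:=\sup_{\substack{0\le\eta\le\mu\\ \eta\ne0}}\frac{|f(\mu)-f(\mu-\eta)|}{[\eta]\,[\mu]^{1+(\Re z-p)/r}\,V(\mu)^{n-1}}.
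\]
When $\Re z=p$, this implies that for $\mu',\mu''\le\mu$,
\begin{equation}\label{lip}
|f(\mu')-f(\mu'')|\le2\|f\|[\mu'-\mu''][\mu]V(\mu)^{n-1},\qquad|f(\mu)|\le\|f\|[\mu]^2V(\mu)^{n-1}.
\end{equation}
For $t\ge1$, put
\[
T_tf(\mu):=\E f(\mu Z_t),\qquad P_tf(\mu):=\E f(\mu Y_t)=e^{-z\gamma(p)t/p}\,T_tf(\mu).
\]
These operators have the semigroup property. By \eqref{crude} and H\"older's inequality, they are bounded on $\cB_z$, locally uniformly in $(t,z)$.

\begin{proposition}\label{prop:gap}
On a disc $\mathbb D$ centered at $p$ there are an analytic function $\Gamma$, with $\Gamma(p)=\gamma(p)$, and uniformly bounded rank-one projections $\Pi_z$ of $\cB_z$, such that for $t\ge1$,
\[
T_t\Pi_z=\Pi_zT_t=e^{t\Gamma(z)}\Pi_z,\qquad\|T_t-e^{t\Gamma(z)}\Pi_z\|\le Ce^{(\gamma(p)-c)t}.
\]
We have $\Pi_pf=\fm(f)h$, where $h>0$ on $\cC\setminus\{0\}$ and $\fm(f)>0$ for every nonzero $f\ge0$. On $\cB_{p+\ii\tau}$ we have $\|T_t\|\le Ce^{(\gamma(p)-c)t}$, uniformly for $\tau$ in any compact subset of $\R\setminus\{0\}$.
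\end{proposition}

\begin{proof}
In Steps 1--3 we take $z=p+\ii\tau$. Then $\sup_{t\ge1}\|P_t\|<\infty$, by \eqref{ca}, \eqref{cb} and H\"older's inequality with exponents $2n$, $2n$ and $n/(n-1)$.

\emph{Step 1: compactness.} Fix $t\ge1$ and let $\cK_N=\{\mu\in\cC:[\mu]=1,\ [\mu]_\theta\le N\}$. By \eqref{center}, every nonzero $\mu$ with $V(\mu)\le N[\mu]^2$ is a multiple of a translate of an element of $\cK_N$.

Any sequence $\mu^k\in\cK_N$ satisfies $(\mu^k_j)^r\le Ne^{-\theta|j|}$. So a subsequence converges weakly to a nonzero finite measure $\mu^\infty$. By Fatou's lemma and \eqref{crude}, $\mu^\infty Y_t\in\cC$ almost surely, and $V(\mu^kY_t+\mu^\infty Y_t)$ is bounded in every $L^q(\Omega)$. By continuity of the kernel and dominated convergence, $[\mu^kY_t-\mu^\infty Y_t]\to0$ almost surely. Thus \eqref{lip} gives, along the subsequence,
\begin{equation}\label{compact}
\sup_{\|f\|\le1}\|f(\mu^kY_t)-f(\mu^\infty Y_t)\|_q\longrightarrow0\qquad\text{for every }q<\infty.
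\end{equation}

\emph{Step 2: the essential spectrum.} Let $\|f\|\le1$ and $a\le b\ne0$, and let $\alpha\in[0,1]$ be a minimizer for $H(a,b)$. We have $|1-(1-\alpha)^z|\le C\alpha^r\le2C[a]/[b]$. Comparing $f(b)$ and $f(b-a)$ with $f((1-\alpha)b)$ gives
\[
|f(b)-f(b-a)|\le2H(a,b)V(b)^{n-1}+C[a]\,|f(b)|/[b].
\]
Take $a=\eta Y_t$ and $b=\mu Y_t$, where $\eta\le\mu$ and $[\mu]=1$. Lemmas \ref{lem:confine} and \ref{lem:H} and H\"older's inequality yield
\begin{equation}\label{DF}
\frac{|P_tf(\mu)-P_tf(\mu-\eta)|}{[\eta]V(\mu)^{n-1}}\le C\epsilon_t'+\frac C{V(\mu)^{n-1}}\Big\|\frac{f(\mu Y_t)}{[\mu Y_t]}\Big\|_{\frac{2n}{2n-1}}.
\end{equation}
By \eqref{lip}, \eqref{ca} and \eqref{cb}, the last term is at most $C(e^{-ct}+1/V(\mu))^{n-1}$. Fix $t\in\N$ and $N$ so that the right side of \eqref{DF} is at most $1/10$ whenever $V(\mu)\ge N$.

Suppose that $\|f_k\|\le1$ and $f_k\to0$ pointwise. By \eqref{compact} and dominated convergence, $\sup_{\cK_N}\|f_k(\mu Y_t)\|_q\to0$ for every $q$. Also $|f_k(b)|/[b]\le|f_k(b)|^{1/2}V(b)^{(n-1)/2}$ by \eqref{lip}. So the last term in \eqref{DF} tends to zero uniformly on $\cK_N$, and
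\[
\limsup_k\|P_tf_k\|\le1/10.
\]
By \eqref{lip} and separability, every sequence in the unit ball has a subsequence that converges pointwise to an element of the ball. The image of the ball under $P_t$ therefore has no infinite $\frac12$-separated subset. It is covered by finitely many balls of radius $\frac12$. By Nussbaum's formula \cite{Nussbaum}, the essential spectral radius of $P_t=P_1^t$ is at most $\frac12$. Hence, outside some disc of radius less than one, the spectrum of $P_1$ consists of finitely many eigenvalues of finite multiplicity.

\emph{Step 3: eigenvalues of modulus one.} We first show that
\begin{equation}\label{positive}
\liminf_{t\to\infty}P_tf(\1_{Q_0})>0\qquad\text{for every nonzero }f\ge0\text{ in }\cB_p.
\end{equation}
By Lemma \ref{lem:support}, $P_2f>0$ on $\cC\setminus\{0\}$. By \eqref{compact} with $t=1$, it follows that $\inf_{\cK_N}P_3f>0$. Therefore
\[
[\mu]^{2n}\le C_NP_3f(\mu)+N^{-n}V(\mu)^n\qquad(\mu\in\cC).
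\]
Insert $\mu=\1_{Q_0}Y_t$ and take expectations. The left side is bounded below by \eqref{sandwich} and \eqref{smooth}, and the last term is at most $CN^{-n}$. A large $N$ gives \eqref{positive}. Since $(\int\mu)^p$ belongs to $\cB_p$, the spectral radius of $P_1$ on $\cB_p$ is one.

Now let $P_1f=\omega f$ with $|\omega|=1$ and $0\ne f\in\cB_{p+\ii\tau}$. Then $|f|\in\cB_p$ and $g:=P_2|f|-|f|\ge0$. The sums $\sum_{k\le K}P_{2k}g$ telescope and are bounded, so $g=0$ by \eqref{positive}. Thus $|\E f(\mu Y_2)|=\E|f(\mu Y_2)|$. By Lemma \ref{lem:support} and continuity, all values of $f$ lie on one ray from the origin. This forces $\tau=0$ and $\omega=1$.

Such an $f$ is a multiple of $|f|=P_2|f|$, which has no zero on $\cC\setminus\{0\}$. So the eigenspace is one-dimensional and is spanned by a positive $h$. There is no Jordan block, because the powers of $P_1$ are bounded. This proves the gap on $\cB_p$, and $\fm$ is strictly positive by \eqref{positive}. It also shows that the spectral radius is less than one when $\tau\ne0$.

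\emph{Step 4: dependence on $z$.} Multiplication by $[\mu]^{(z-p)/r}$ is an isomorphism $J_z:\cB_p\to\cB_z$, and $J_z$ and $J_z^{-1}$ are locally bounded in $z$. To check this, bound the two values of the function separately when $[\eta]\ge[\mu]/2$. Otherwise use the mean value theorem and $0\le[\mu]-[\mu-\eta]\le[\eta]$.

The operators $J_z^{-1}T_tJ_z$ on $\cB_p$ are locally bounded, and their values at fixed $f$ and $\mu$ are analytic in $z$. The norm is a supremum of linear combinations of such values, so Cauchy's inequalities give analyticity in operator norm. Perturbation theory for an isolated simple eigenvalue \cite[Chapter VII]{Kato} now gives $\Gamma$, $\Pi_z$ and the bounds for integer $t$. Upper semicontinuity of the spectral radius gives the uniformity in $\tau$.

For real $t\ge1$, the operator $T_t$ commutes with $T_1$. So it acts on the range of $\Pi_z$ by a scalar that is analytic in $z$, and multiplicative and locally bounded in $t$. For real $z$ this scalar is real, and hence equals $e^{t\Gamma(z)}$. The identity extends to $\mathbb D$. Writing $T_t=T_{t'}T_k$ with $t'\in[1,2)$ and $k$ an integer extends the bounds to real $t$.
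\end{proof}

\subsection{Moments and tails}

The next lemma allows us to treat the nonlinearity as a perturbation.

\begin{lemma}\label{lem:nonlinear}
Let $q>1\vee p_*$, so that $\gamma(q)>0$, and put $m_t=\|M_0(u(t))\|_q\ge1$. Then $m_t\le Ce^{\gamma(q)t/q}$, and
\[
\|M_0(u(t)-u(s)Z_{s,t})\|_q\le Ce^{\gamma(q)(t-\epsilon_0s)/q}\qquad(s\ge0,\ t\ge s+1).
\]
\end{lemma}

\begin{proof}
Take $s=t_0<\dots<t_k=t$ with steps in $[1,2]$. Then
\[
u(t)-u(s)Z_{s,t}=\sum_{i=1}^k\big(u(t_i)-u(t_{i-1})Z_{t_{i-1},t_i}\big)Z_{t_i,t}.
\]
By (Z2) and \eqref{ca} with $q$ in place of $p$, we have $\|\sum_j\bar Z_t(j,0)\|_q\le Ce^{\gamma(q)t/q}$. So \eqref{mink} and Lemma \ref{lem:local}(ii) give
\[
\|M_0(u(t)-u(s)Z_{s,t})\|_q\le C\sum_{i=1}^ke^{\gamma(q)(t-t_i)/q}\,m_{t_{i-1}}^{1-\epsilon_0}.
\]
Take $s=0$. The finite number $A=\sup_{t\le T}e^{-\gamma(q)t/q}m_t$ satisfies $A\le C+CA^{1-\epsilon_0}$, uniformly in $T$. This proves the first bound. Inserting it in the display proves the second.
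\end{proof}

For the rest of the paper $p$ is admissible. Put $F_t^z(\mu):=\E\langle\mu,u(t)\rangle^z$.

\begin{lemma}\label{lem:mellin}
We have $\Gamma=\gamma$ on the real points near $p$. Uniformly for $z$ in a smaller disc and $t\ge1$,
\begin{equation}\label{mellin}
F_t^z=e^{t\Gamma(z)}G^z+O(e^{(\gamma(p)-c)t})\quad\text{in }\cB_z,
\end{equation}
where $G^z(\mu)$ is analytic in $z$ and $G^p=c_\sigma h$ with $c_\sigma>0$. Also $\|F_t^{p+\ii\tau}\|\le Ce^{(\gamma(p)-c)t}$ for $\tau$ in any compact subset of $\R\setminus\{0\}$. The same statements hold for $\E u(t,0)^z$, with an analytic coefficient $C_\sigma(z)$ such that $C_\sigma(p)>0$.
\end{lemma}

\begin{proof}
The function $F_0^z(\mu)=(\int\mu)^z$ belongs to $\cB_z$. By (Z2),
\[
T_sF_t^z(\mu)=\E\langle\mu,u(t)Z_{t,t+s}\rangle^z.
\]
In the linear case, therefore, $F_t^z=T_tF_0^z$ and $\E U(t,0)^z=\E F_{t-1}^z(Z_1(0,\cdot))$. All claims then follow from Proposition \ref{prop:gap}, with $c_\sigma=\fm(F_0^p)>0$. The coefficient stays away from zero near $p$, which identifies $\Gamma$ with $\gamma$. In particular, $\gamma$ is analytic on $(p_*,\infty)$.

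Now let $\sigma$ be nonlinear. Take $1\le a=\Re z\le q$ and $s\in[1,2]$, and write $v=u(t+s)$ and $v'=u(t)Z_{t,t+s}$. For $\eta\le\mu$, grouping the terms in two ways gives
\begin{align*}
&\big|\langle\mu,v\rangle^z-\langle\mu-\eta,v\rangle^z-\langle\mu,v'\rangle^z+\langle\mu-\eta,v'\rangle^z\big|\\
&\qquad\le C\langle\mu,v+v'\rangle^{a-1}\min\big\{\langle\eta,v+v'\rangle,\langle\mu,|v-v'|\rangle\big\}\\
&\qquad\le C\langle\mu,v+v'\rangle^{a-1}\langle\eta,v+v'\rangle^r\langle\mu,|v-v'|\rangle^{1-r}.
\end{align*}
Apply the inequalities of H\"older and Minkowski, Lemma \ref{lem:local}(ii), and $(\int\mu)^r\le[\mu]$. Since $r\le1/2$, we obtain
\begin{equation}\label{defect}
\|F_{t+s}^z-T_sF_t^z\|\le Cm_t^{a-\epsilon_0/2}.
\end{equation}
If $q>p$ is close to $p$, Lemma \ref{lem:nonlinear} bounds this by $Ce^{(\gamma(p)-c)t}$. Shrink the disc so that $\Re\Gamma>\gamma(p)-c/2$ on it. Then $e^{-t\Gamma(z)}\Pi_zF_t^z$ converges exponentially fast to a limit $G^z$. Iterating \eqref{defect} and using Proposition \ref{prop:gap} bounds $(1-\Pi_z)F_t^z$ and $F_t^{p+\ii\tau}$. This proves \eqref{mellin}, and $G^z(\mu)$ is a uniform limit of analytic functions. The statements for $u(t,0)$ follow from
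\[
\E u(t,0)^z=\E F_{t-1}^z(Z_1(0,\cdot))+O(m_{t-1}^{a-\epsilon_0}).
\]

It remains to prove positivity. The function $C_\sigma(p)=\lim e^{-\gamma(p)t}\E u(t,0)^p$ is analytic on the admissible half-line and vanishes exactly where $c_\sigma$ does. Suppose it has a zero. There the convex function $\bar\gamma(q)=\limsup t^{-1}\log\E u(t,0)^q$ is strictly smaller than $\gamma$. By continuity this remains true nearby, so $C_\sigma$ vanishes on an interval, and hence everywhere.

By the moment comparison principle \cite{JKM,CK}, the integer moments of $u$ dominate those of the solution with coefficient $\mathrm L_\sigma w$. So we can take for $p$ an admissible integer with $\bar\gamma(p)>0$. With $q=p$, put $\beta=\limsup t^{-1}\log m_t\in(0,\gamma(p)/p]$. Since $e^{-\gamma(p)t}\fm(F_t^p)\to0$, summing \eqref{defect} gives
\[
\fm(F_t^p)\le C\sum_{k\ge0}e^{-\gamma(p)k}\,m_{t+k}^{p-\epsilon_0/2}.
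\]
On the other hand, $T_1F_t^p(\mu)\ge c\max_j\mu_j^p\cdot\E\langle\1_{Q_0},u(t)\rangle^p$, and $\max_j\mu_j^p$ belongs to $\cB_p$. Applying $\fm$ shows that $\E\langle\1_{Q_0},u(t)\rangle^p\le C\fm(F_t^p)$. Finally, \eqref{mink} and Lemma \ref{lem:local}(ii) give
\[
m_{t+1}\le C\|\langle\1_{Q_0},u(t)\rangle\|_p+Cm_t^{1-\epsilon_0}.
\]
These three bounds imply $\beta\le(1-\epsilon_0/(2p))\beta$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:tails}
We have $\gamma''(p)>0$. For all $\mu\in\cC$, $t\ge1$ and $y>0$,
\begin{equation}\label{weak}
\P\{\langle\mu,u(t)\rangle>y\}\le Ct^{-1/2}e^{\gamma(p)t}y^{-p}[\mu]^{2n}.
\end{equation}
If $\log y_t=\gamma'(p)t+o(\sqrt t)$, then with $K_\sigma=c_\sigma/(p\sqrt{2\pi\gamma''(p)})$,
\begin{equation}\label{BR}
t^{1/2}e^{-\gamma(p)t}y_t^p\,\P\{\langle\mu,u(t)\rangle>y_t\}\longrightarrow K_\sigma h(\mu).
\end{equation}
\end{lemma}

\begin{proof}
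Let $\mu\ne0$. The finite measure $\rho_t(dx)=e^{px-\gamma(p)t}\,\P\{\log\langle\mu,u(t)\rangle\in dx\}$ has Fourier transform $e^{-\gamma(p)t}F_t^{p+\ii\tau}(\mu)$. By \eqref{mellin} and Cauchy's inequalities, its normalization has variance $\gamma''(p)t+O(1)$. The characteristic function of the normalization tends to zero at every $\tau\ne0$, so this variance is unbounded. Hence $\gamma''(p)>0$.

Let $\varphi$ be continuous and integrable, with compactly supported Fourier transform. We use Fourier inversion, Lemma \ref{lem:mellin}, and the expansion
\[
\Gamma(p+\ii\tau)=\gamma(p)+\ii\tau\gamma'(p)-\tfrac12\tau^2\gamma''(p)+O(|\tau|^3).
\]
They show that $\sqrt t\int\varphi(x-\log y)\rho_t(dx)$ is bounded uniformly in $t$ and $y$, and that for $y=y_t$ it converges to $G^p(\mu)(2\pi\gamma''(p))^{-1/2}\int\varphi$. In particular $\sqrt t\rho_t$ gives uniformly bounded mass to unit intervals. The usual approximation \cite[Chapter 10]{Breiman} then extends both statements to $\varphi(x)=e^{-px}\1_{x>0}$.

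This proves \eqref{BR}. Since \eqref{mellin} holds in norm, it also proves \eqref{weak} uniformly for $\mu$ supported in one cube. For general $\mu$, use $\langle\mu,u\rangle^r\le\sum_j\langle\mu\1_{Q_j},u\rangle^r$ and the fact that the weak $L^{2n}$ quasi-norm is equivalent to a norm, as $2n>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Lemma \ref{lem:mellin} gives analyticity and \eqref{eq:moments}, and Lemma \ref{lem:tails} gives $\gamma''>0$. The proof of \eqref{BR} applies to $u(t,0)$, with $C_\sigma(p)$ in place of $G^p(\mu)$. Since $t^{-1/2}e^{\gamma(p)t}b_t^{-p}=e^{-\lambda t}$, this is \eqref{eq:tail}.
\end{proof}

\section{Proof of Theorem \ref{islands}}\label{sec5}

In this section we first describe a single island and then add up the blocks. Write
\[
g_t:=u(t,\cdot)/b_t,\qquad\nu_t:=e^{\lambda t}\,\P\{g_t\in\cdot\}.
\]
By Lemma \ref{lem:nonlinear} and Markov's inequality, for $t/2\le s\le t-1$ and $x>0$,
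\begin{equation}\label{err}
e^{\lambda t}\,\P\{M_j(u(t)-u(s)Z_{s,t})>xb_t\}\le Ce^{-ct}x^{-p}.
\end{equation}
In the linear case the left side is zero. The first lemma shows that an island has bounded width.

\begin{lemma}\label{lem:two}
For $t\ge2$, $x,y>0$ and $j\in\Z^d$,
\[
\nu_t\{M_0>x,\ M_j>y\}\le C(xy)^{-p/2}\big(e^{-c|j|}+e^{-ct}\big).
\]
In particular, $\nu_t\{M_0>x\}\le Cx^{-p}$.
\end{lemma}

\begin{proof}
Let $s=t/2$ and $\mu^j=\sup_{y\in Q_j}Z_{s,t}(\cdot,y)$, so that $M_j(u(s)Z_{s,t})\le\langle\mu^j,u(s)\rangle$. Condition on $Z_{s,t}$, and bound the probability of an intersection by the geometric mean of the two probabilities. By \eqref{weak} and (Z2),
\begin{align*}
e^{\lambda t}\,\P\{\langle\mu^0,u(s)\rangle>xb_t,\ \langle\mu^j,u(s)\rangle>yb_t\}&\le C(xy)^{-p/2}e^{-\gamma(p)s}\,\E\big([\mu^0]^n[\mu^j]^n\big)\\
&\le C(xy)^{-p/2}\|S_s(0)S_s(j)\|_n^n.
\end{align*}
With \eqref{cc}, this proves the lemma for $u(s)Z_{s,t}$. Every remaining term involves an error event from \eqref{err}. By the Cauchy--Schwarz inequality, it contributes at most $Ce^{-ct}(xy)^{-p/2}$.
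\end{proof}

\begin{lemma}\label{lem:shape}
There are $\kappa_0>0$ and a random continuous $\Theta_0\ge0$ with $M_0(\Theta_0)=1$, whose law does not depend on $\sigma$, such that the following holds. For each $\epsilon>0$, the restriction of $\nu_t$ to $\{M_0>\epsilon\}$ converges weakly, for locally uniform convergence, to the restriction of
\[
\nu:=\kappa_0\int_0^\infty\P\{a\Theta_0\in\cdot\}\,pa^{-p-1}da.
\]
\end{lemma}

\begin{proof}
We approximate the kernel of the last $s$ units of time by a kernel of rank one. Fix a closed cube $D\supset Q_0$ and an integer $s\ge2$, and let $\tilde Z_{a,b}(y,x)=Z_{t-b,t-a}(x,y)$. By (Z2), the pair $(\tilde Z_1,\tilde Z_{1,s})$ has the law of $(Z_1,Z_{1,s})$. It is independent of $u(t-s)$. Put
\[
\zeta=\sup_{y\in D}\tilde Z_1(y,\cdot),\qquad\omega_\delta=\sup_{\substack{y,y'\in D\\|y-y'|\le\delta}}|\tilde Z_1(y,\cdot)-\tilde Z_1(y',\cdot)|,\qquad\zeta^s=\zeta\tilde Z_{1,s}.
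\]
By (Z3) and dominated convergence, $V(\zeta)$ has all moments and $\|[\omega_\delta]\|_{2n}\to0$ as $\delta\to0$.

Take a finite continuous partition of unity $(\chi_l)$ on $D$, where $\chi_l$ is supported within distance $\delta$ of a point $y_l\in D$. Let $\alpha_l\in[0,1]$ be the coefficient of Lemma \ref{lem:memory} for $\eta=\tilde Z_1(y_l,\cdot)\le\zeta$ and the kernel $\tilde Z_{1,s}$. With $\alpha(y)=\sum_l\alpha_l\chi_l(y)$,
\[
\sup_{y\in D}|\tilde Z_s(y,\cdot)-\alpha(y)\zeta^s|\le\eta^s:=\omega_\delta\tilde Z_{1,s}+\sum_l|\tilde Z_s(y_l,\cdot)-\alpha_l\zeta^s|.
\]
Let $\delta=\delta(s)$ tend to zero slowly enough. By \eqref{ca} and Lemma \ref{lem:memory}, $\beta_s:=e^{-\gamma(p)s}\,\E([\eta^s]^{2n})\to0$.

Set $g_t^s=\alpha(\cdot)\langle\zeta^s,u(t-s)\rangle/b_t$. By \eqref{weak} and \eqref{err},
\begin{equation}\label{rankone}
\limsup_{t\to\infty}e^{\lambda t}\,\P\Big\{\sup_D|g_t-g_t^s|>x\Big\}\le C\beta_sx^{-p}.
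\end{equation}
Let $\chi=(M_0-\epsilon)_+\wedge1$. Condition on $\tilde Z$ and apply \eqref{BR}, with \eqref{weak} for domination. Since $\alpha\le1$, the measure $\chi\,e^{\lambda t}\P\{g_t^s\in\cdot\}$ converges weakly on $C(D)$ to $\chi\nu^s$, where
\[
\nu^s:=K_\sigma e^{-\gamma(p)s}\,\E\Big[h(\zeta^s)\int_0^\infty\delta_{a\alpha(\cdot)}\,pa^{-p-1}da\Big].
\]
By \eqref{rankone} and Lemma \ref{lem:two}, the bounded Lipschitz distance between $\chi\nu_t$ and $\chi\nu^s$ has upper limit at most $C(x\epsilon^{-p}+\beta_sx^{-p})$, for every $x<\epsilon/2$. This distance is complete on finite positive measures. So $\chi\nu_t$ converges as $t\to\infty$, and its limit is $\lim_s\chi\nu^s$.

The limits are consistent in $D$ and $\epsilon$, and they define a measure $\nu$ on $\{M_0>0\}$. It is homogeneous of degree $-p$, because each $\nu^s$ is. This gives the stated polar form and $\nu\{M_0=\epsilon\}=0$. The measure is nonzero by \eqref{eq:tail}, and it depends on $\sigma$ only through the factor $K_\sigma$.
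\end{proof}

\begin{lemma}\label{lem:block}
There are $\kappa>0$ and $\Theta$, with the properties listed in Theorem \ref{islands}, such that the following holds. Let $B=B(t)$ be a cube made of unit cubes $Q_j$, whose side tends to infinity and is at most $t^3$. For every test function, uniformly in $x$,
\[
\frac{e^{\lambda t}}{|B|}\,\E\Phi(x,g_t\1_B)\longrightarrow\kappa\int_0^\infty\E\Phi(x,a\Theta)\,pa^{-p-1}da.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:two}, the left side is Lipschitz in $x$ uniformly in $t$. So we fix $x$ and omit it. Use $M_j\wedge1\le y+\1_{M_j>y}$ in Lemma \ref{lem:two} and optimize over $y$. This gives
\begin{equation}\label{AC}
\int_{M_0>\epsilon}(M_j\wedge1)\,d\nu_t\le C_\epsilon\big(e^{-c|j|}+e^{-ct}\big).
\end{equation}
In the limit, $\E[M_j(\Theta_0)\wedge1]\le Ce^{-c|j|}$. So $\sum_jM_j(\Theta_0)<\infty$ almost surely.

For $g\ne0$ with $\sum_jM_j(g)<\infty$, let
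\[
\varpi(g):=\frac{(M_0(g)-\frac12\sup|g|)_+}{\sum_j(M_j(g)-\frac12\sup|g|)_+}.
\]
This weight is unchanged when $g$ is multiplied by a positive constant, and its values on the $\Z^d$-translates of $g$ sum to one. The function $\Psi=\varpi\Phi$ is bounded and continuous for the norm $\sum_jM_j$. It vanishes unless $M_0>\epsilon/2$. By stationarity,
\[
e^{\lambda t}\,\E\Phi(g_t\1_B)=\sum_{j:\,Q_j\subset B}\int\Psi(g\1_{B-j})\,\nu_t(dg).
\]
The terms are uniformly bounded. Consider any $j=j(t)$ with $\dist(j,B^c)\to\infty$. Lemma \ref{lem:shape} gives convergence of $g$ restricted to $\bigcup_{|i|\le R}Q_i$. By \eqref{AC}, the remainder satisfies
\[
\int_{M_0>\epsilon/2}\Big(1\wedge\sum_{R<|i|\le Ct^3}M_i\Big)d\nu_t\le Ce^{-cR}+o(1).
\]
So $g\1_{B-j}$ converges weakly for the norm $\sum_iM_i$ on $\{M_0>\epsilon/2\}$, and the term tends to $\int\Psi\,d\nu$. The average over $j$ has the same limit.

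Substituting $a\mapsto a/\sup\Theta_0$ puts $\int\Psi\,d\nu$ in the required form, with
\[
\kappa=\kappa_0\,\E\big[\varpi(\Theta_0)(\sup\Theta_0)^p\big].
\]
Here $\Theta$ is $\Theta_0/\sup\Theta_0$ under the probability with density proportional to $\varpi(\Theta_0)(\sup\Theta_0)^p$. This weight is at most $2^p$, and $\Theta\le\Theta_0\wedge1$. Hence $\E M_j(\Theta)\le Ce^{-c|j|}$.

To see that $\kappa>0$, let $N$ count the cubes $Q_j\subset B$ with $M_j(g_t)>2$. By \eqref{eq:tail} and Lemma \ref{lem:two}, $\E N\ge c|B|e^{-\lambda t}$ and $\E N^2\le C|B|e^{-\lambda t}$. So $\P\{N>0\}\ge c|B|e^{-\lambda t}$, and the limit is positive for $\Phi(g)=(\sup|g|-1)_+\wedge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{islands}]
Call a cube $Q_j$ \emph{high} if $M_j(g_t)>\epsilon$. The blocks cut by the boundary of $\Lambda_L$ meet $o(e^{\lambda t})$ unit cubes. By Lemma \ref{lem:two}, with probability tending to one none of these is high, and we discard these blocks.

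In each remaining block, let $\Lambda_i'$ be the union of the unit cubes at distance at least $2t^2$ from $\Lambda_i^c$. Replacing $\Lambda_i$ by $\Lambda_i'$ changes the sum in the theorem by at most
\[
C\sum_i\sum_{Q_j\subset\Lambda_i}\1_{\{Q_j\text{ high}\}}\Big(1\wedge\sum_{Q_k\subset\Lambda_i\setminus\Lambda_i'}M_k(g_t)\Big).
\]
The cubes $Q_j$ within distance $3t^2$ of $\Lambda_i^c$ contribute $O(1/t)$ to the expectation. The others contribute $o(1)$, by \eqref{AC}.

Next, replace $u$ on $\Lambda_i'$ by $u^A$, where $A$ is the $t^2$-neighborhood of $\Lambda_i'$. By Lemma \ref{lem:local}(i), the expected total change is at most $Cb_t^{-1}e^{\lambda t+Ct-t^2}\to0$. The resulting summands $\Phi_i$ are independent. For $s>0$, the map $1-e^{-s\Phi}$ is again a test function. By Lemma \ref{lem:block} and a Riemann sum,
\[
\sum_i\E[1-e^{-s\Phi_i}]\longrightarrow\kappa\int_{[-1,1]^d}\int_0^\infty\E\big[1-e^{-s\Phi(x,a\Theta)}\big]\,pa^{-p-1}da\,dx.
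\]
The terms on the left tend to zero uniformly. Therefore $\E\exp(-s\sum_i\Phi_i)$ converges to the Laplace transform of the Poisson sum.
\end{proof}

\section{Proof of Theorem \ref{averages}}\label{sec6}

In this section we show that the islands account for all fluctuations of the average. For $\epsilon\in(0,1)$, write
\[
\int_{\Lambda_L}g_t=\Sigma_t^\epsilon+R_t^\epsilon,\qquad\Sigma_t^\epsilon:=\int_{\Lambda_L}(g_t-\epsilon)_+,\qquad R_t^\epsilon:=\int_{\Lambda_L}(g_t\wedge\epsilon).
\]

\begin{lemma}\label{lem:small}
If $p<1$, then $\E R_t^\epsilon\le C\epsilon^{1-p}$ for $t\ge2$. If $p<2$, then $\limsup_t\Var(R_t^\epsilon)\le C\epsilon^{2-p}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:two}, $\E R_t^\epsilon\le C\int_0^\epsilon x^{-p}dx$. For the variance, let $\eta_j=\int_{Q_j\cap\Lambda_L}(g_t\wedge\epsilon)$. Integrating the bound of Lemma \ref{lem:two} over $(x,y)\in(0,\epsilon)^2$ gives
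\[
\E[\eta_i\eta_j]\le Ce^{-\lambda t}\epsilon^{2-p}\big(e^{-c|i-j|}+e^{-ct}\big).
\]
So the pairs with $|i-j|\le t^3$ contribute at most $C\epsilon^{2-p}$. For each of the other $O(e^{2\lambda t})$ pairs, Lemma \ref{lem:local}(i) bounds the covariance by $e^{Ct-t^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{averages}]
Since $0\le\Theta\le1$, the decay of $\E M_j(\Theta)$ implies $\E(\int\Theta)^2<\infty$. Hence the points $A_k\int\Theta_k$ form a Poisson process with intensity
\begin{equation}\label{levy}
2^d\kappa\,\E\Big[\Big(\int\Theta\Big)^p\Big]\,pa^{-p-1}da.
\end{equation}
Apply Theorem \ref{islands} to bounded Lipschitz functions of $\int(g-\epsilon)_+$ that vanish at zero. The number of blocks containing a value above $\epsilon$ is tight, by Lemma \ref{lem:two}. So the ranked masses $\int_{\Lambda_i}(g_t-\epsilon)_+$ converge in law, in $\ell^1$, to the ranked values of $\int(A_k\Theta_k-\epsilon)_+$. In particular, $\Sigma_t^\epsilon$ converges in law to their sum $\Sigma^\epsilon$.

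Let $p<1$. Removing the truncation changes the ranked masses by at most $R_t^\epsilon$ in $\ell^1$. By Lemma \ref{lem:small}, the ranked masses $\int_{\Lambda_i}g_t$ converge in law in $\ell^1$ to the ranked points of \eqref{levy}. Their sum is positive $p$-stable, and the points divided by their sum have law $\mathrm{PD}(p,0)$ \cite{PY}. This proves (i).

Let $1\le p<2$. We have
\[
\int_{\Lambda_L}\big(g_t-\E[g_t(0)\wedge1]\big)=\Sigma_t^\epsilon-2^d\int_\epsilon^1\nu_t\{g(0)>x\}\,dx+(R_t^\epsilon-\E R_t^\epsilon).
\]
By \eqref{eq:tail}, the middle term converges to a constant $-c_\epsilon$. By Lemma \ref{lem:small} and completeness of the bounded Lipschitz metric, the left side converges in law. Its limit is also the limit in law of $\Sigma^\epsilon-c_\epsilon$ as $\epsilon\to0$.

To identify it, put $J_\epsilon(a)=\int(a\Theta-\epsilon)_+$, which increases to $a\int\Theta$. Up to a term linear in $\tau$, the logarithm of $\E e^{\ii\tau\Sigma^\epsilon}$ is
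\[
2^d\kappa\int_0^\infty\E\big[e^{\ii\tau J_\epsilon(a)}-1-\ii\tau\sin J_\epsilon(a)\big]\,pa^{-p-1}da.
\]
The bracket is bounded by a constant times $1\wedge(a\int\Theta)^2$, so dominated convergence applies. The limit is therefore infinitely divisible, with no Gaussian part and with L\'evy measure \eqref{levy}. This is a totally skewed $p$-stable law.

Finally, if $p>1$, changing the centering to $a_t=1$ subtracts $2^d\int_1^\infty\nu_t\{g(0)>x\}\,dx$. By \eqref{eq:tail} and Lemma \ref{lem:two}, this converges to a finite constant. This proves (ii).
\end{proof}

\end{document}
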